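\documentclass[12pt,fleqn,leqno]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\LL{\mathcal L}
\def\NN{\mathcal N}
\def\OO{\mathcal O}
\def\KK{\mathcal K}
\def\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newcommand{\head}[1]{\par\vspace{12pt}\textbf{#1}}
\newcommand{\step}[1]{\par\vspace{6pt}#1.\ }
\newcommand{\done}{\hfill$\square$\par\vspace{6pt}}

\begin{document}

\title{\bf $C^1$ Regularity for the Normalised Parabolic \\
$p$-Laplace Equation in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\par \leftskip=2cm \rightskip=2cm \footnotesize

We show that every viscosity solution to the normalised parabolic
$p$-Laplace equation in two space dimensions is continuously
differentiable in space and time, for every $1<p<\infty$. The time
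derivative, so far known only to be bounded, has an interior modulus
of continuity that depends only on $p$ and the supremum norm of the
solution. In any dimension we show that the time derivative is
continuous at each critical point where the solution has at most
quadratic oscillation along a sequence of scales. The proof combines
a strong maximum principle for the time derivative across the
critical set with a comparison principle for time increments. At the
remaining critical points in the plane we use an exit time estimate
and the scaling symmetry of the equation.

\par}

\section{Introduction}

Equations of $p$-Laplace type have smooth solutions as long as the
gradient does not vanish, and their regularity theory is therefore
concerned with what happens at \emph{critical points}. H\"older
continuity of the gradient is due to Ural'tseva \cite{Ur} in the
elliptic case (for $p>2$) and to DiBenedetto and Friedman \cite{DF}
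for the parabolic equation in divergence form. The \emph{normalised}
parabolic equation \eqref{eq} below is not in divergence form. It
governs the limiting value functions of tug-of-war games with noise
and finite horizon (see \cite{PS} and \cite{MPR}) and also appears in
image processing (see \cite{Do}). Jin and Silvestre \cite{JS} proved
that the \emph{space} derivatives of its solutions are H\"older
continuous. Progress on the \emph{time} derivative has been slower.
H{\o}eg and Lindqvist \cite{HL} showed that it is locally square
integrable when $p<14/5$. Dong, Peng, Zhang and Zhou \cite{DPZZ}
obtained integrability with an exponent larger than two for a wider
range of $p$, which in the plane includes every $p>1$. Recently Lee
and Yun \cite{LY} proved that the time derivative is locally bounded
for all $1<p<\infty$, noting that their estimate does not give its
continuity. To our knowledge it has remained open, for each $p\ne2$
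and in each dimension $n\ge2$, whether solutions are $C^1$ functions
of space and time.

In this paper we answer this question affirmatively for $n=2$ and all
$1<p<\infty$. For $n\ge3$ our answer is partial: we prove continuity
of the time derivative at all points except possibly those critical
points at which the oscillation of the solution over cylinders of
radius $r$, divided by $r^2$, tends to infinity as $r\downarrow0$.

In Section 2 we state the problem and the known facts that we use. In
Section 3 we prove that a positive maximum of the time derivative,
attained at a non-critical point, spreads through the critical set
(Theorem 2). In Section 4 we derive a comparison principle for time
increments (Lemma 4) and combine it with this fact to obtain the
result in arbitrary dimension (Theorem 7 and Corollary 8). Example 9
applies it to convex and concave solutions. In Section 5 we treat the
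remaining critical points in the plane and prove the main result
(Theorem 12).

The closest earlier result is due to Kim and Yun \cite{KY}, who
proved that the time derivative is H\"older continuous for the
equation in divergence form with $p>2$, starting from the bound in
\cite{LLYZ}. Their proof uses energy estimates, which have no direct
counterpart for the normalised equation. It also uses that time
scales like $|x|^{p/(p-1)}$ in their equation and that $p$-harmonic
functions vanish to a higher order than this at critical points (see
\cite{Cp}). For the normalised equation time scales like $|x|^2$,
while for $p>2$ planar $p$-harmonic functions can vanish to an order
smaller than two (see \cite{IM}). Near such a point the time
derivative is a bounded combination of unbounded second derivatives,
and it disappears from the usual blow-up limit.

Several of our tools have precedents. The barrier in Lemma 1 is
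modelled on Caffarelli's arguments for the obstacle problem (see
\cite{Ca}). The separate treatment of small and large gradients in
Lemma 4, with a passage to a coarser scale in the latter case,
follows \cite{LY}. Doubling both space and time variables so as to
bound short time increments by longer ones was used by Kim and Kim
\cite{KK} to prove boundedness of the time derivative for related
equations, and Lemmas 3 and 4 adapt this idea. The passage from a
Lipschitz bound in time to continuity of the time derivative by means
of a short exit time was used in optimal stopping by De Angelis and
Peskir \cite{DP}, and it appears in analytic form in Proposition 11.
Lemma 10 is a local version of the scaling argument of B\'enilan and
Crandall \cite{BC}.

\section{Problem formulation}

In this section we fix the notation and collect the known results
needed in the proofs. The letters $c$ and $C$ denote positive
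constants that may change from line to line.

\step{1}\emph{The equation}. For $n\ge2$ and $1<p<\infty$ we consider
\begin{equation}\label{eq}
u_t=\tr\big(a(\nabla u)D^2u\big)\quad\text{where}\quad
a(\xi)=I+(p-2)\,\frac{\xi\otimes\xi}{|\xi|^2}
\end{equation}
and $\nabla$ and $D^2$ act in $x\in\R^n$. By a \emph{solution} we
mean a continuous viscosity solution, with the operator replaced by
its semicontinuous envelopes at $\xi=0$. Since $p=2$ gives the heat
equation we assume that $p\ne2$. For $z=(x,t)$ we set
$Q_r(z)=B_r(x)\times(t-r^2,t]$ and $Q_r=Q_r(0)$, and $\partial_p$
denotes the parabolic boundary.

The class of solutions is invariant under translations, parabolic
dilations, the maps $u\mapsto c_1u+c_2$ with $c_1,c_2\in\R$, and
locally uniform limits. The comparison principle holds, so that the
absolute difference of two solutions on a closed cylinder is largest
on its parabolic boundary. Each solution is locally a uniform limit,
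as $\eps\downarrow0$, of smooth solutions to \eqref{eq} with $a$
replaced by
\begin{equation}\label{reg}
a_\eps(\xi)=I+(p-2)\,\frac{\xi\otimes\xi}{\eps^2+|\xi|^2}\,.
\end{equation}
For these facts see \cite[Section 5]{JS} and \cite[Section 2]{LY}.

\step{2}\emph{Interior estimates}. There are $\alpha\in(0,1)$ and
$C$, depending only on $n$ and $p$, such that every bounded solution
in $Q_1$ satisfies
\begin{equation}\label{known}
\|\nabla u\|_{C^{\alpha,\alpha/2}(Q_{1/2})}
+\|u_t\|_{L^\infty(Q_{1/2})}\le C\,\|u\|_{L^\infty(Q_1)}\,.
\end{equation}
The first term is estimated in \cite{JS} and the second in
\cite[Theorem 1.1]{LY}. Hence a bounded sequence of solutions has a
subsequence converging locally uniformly together with the gradients.
Suprema, infima and oscillations of $u_t$ are understood in the
essential sense. By continuity of $u$, a bound $u_t\le M$ in a
cylinder gives $u(x,t)-u(x,t-h)\le Mh$ on \emph{every} vertical
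segment in it. When $n=2$ we will also use that $D^2u\in L^2_{loc}$
for all $1<p<\infty$ (see \cite{DPZZ}).

\step{3}\emph{The linearised equation}. Given a solution $u$ we write
\begin{equation}
s=|\nabla u|\quad\&\quad\NN=\{\,s>0\,\}\,.
\end{equation}
On $\NN$ the coefficients in \eqref{eq} are locally H\"older
continuous. By the Schauder estimates $u$ is smooth there, and if
solutions $u_j$ converge to $u$ locally uniformly, then all their
derivatives converge on compact subsets of $\NN$. (We refer to
\cite{Li} for the linear theory.) We need one quantitative form of
this fact. If $|u|\le\Lambda$ in $Q_2$ and $s(z)\ge\lambda$ for some
$z\in\bar Q_1$ and $\lambda\in(0,1)$, then
\begin{equation}\label{utt}
|u_{tt}|\le Cr^{-3}\;\;\text{in}\;\;Q_r(z)\quad\text{with}\quad
r=c\lambda^{1/\alpha}
\end{equation}
where $c$ and $C$ depend only on $n,p,\Lambda$. Indeed, for small $c$
the solution $(u(z+(ry,r^2\tau))-u(z))/(rs(z))$ is bounded in $Q_2$
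by \eqref{known}, and its gradient is bounded in H\"older norm and
stays within $1/2$ of a unit vector. Its derivatives are therefore
bounded in $Q_1$.

On $\NN$ set $\nu=\nabla u/s$ and $\Pi=I-\nu\otimes\nu$, and split
$H=D^2u$ into the blocks $A=\Pi H\Pi$, $g=\Pi H\nu$ and
$H_{\nu\nu}=\nu\cdot H\nu$. Then \eqref{eq} reads
$u_t=\tr A+(p-1)H_{\nu\nu}$. Writing $a=a(\nabla u)$ and
differentiating \eqref{eq} we get $\LL u_t=0$ and $\LL u_{x_i}=0$
where
\begin{equation}\label{L}
\LL F=\tr(aD^2F)+b\cdot\nabla F-F_t\quad\text{with}\quad
b=2(p-2)\,g/s\,.
\end{equation}
This operator does not change when $u$ is multiplied by a constant.
The chain rule and the Cauchy--Schwarz inequality give
\begin{equation}\label{Ls}
\LL s=\frac{|A|^2+(p-1)|g|^2}{s}\quad\&\quad
\LL s^2=2\tr(aH^2)\ge c\,u_t^2\,.
\end{equation}
If $n=2$ and $p>2$ then $\ell=\log s$ satisfies
\begin{equation}\label{log}
\LL\ell\ge c|\nabla\ell|^2-C\frac{u_t^2}{s^2}\,,\quad
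|\LL\ell|\le C\Big(|\nabla\ell|^2+\frac{u_t^2}{s^2}\Big)\,,\quad
|b|\le C|\nabla\ell|\,.
\end{equation}
This follows from $s^2\LL\ell=|A|^2+(p-2)|g|^2-(p-1)H_{\nu\nu}^2$ and
$s^2|\nabla\ell|^2=|g|^2+H_{\nu\nu}^2$, since in this case
$|A|=|u_t-(p-1)H_{\nu\nu}|$ and $(p-1)^2>p-1$.

\step{4}\emph{Stationary solutions}. Solutions $U$ independent of
time are the $p$-harmonic functions (see \cite{JLM}). Let $n=2$. Then
the critical points of a non-constant $U$ in a disc are isolated (see
\cite{BI}). If $1<p<2$ then $U\in C^{2,\beta}_{loc}$ for some
$\beta=\beta(p)\in(0,1)$ (see \cite{IM}), and this implies that
\begin{equation}\label{order}
\nabla U(0)=0\;\;\Longrightarrow\;\;U(x)=U(0)+O(|x|^{2+\beta})\,.
\end{equation}
To see this, note that the quadratic form with Hessian $H=D^2U(0)$ is
a solution, being a limit of rescalings of $U$. Evaluating \eqref{eq}
at eigenvectors gives $\tr H+(p-2)\lambda=0$ for each eigenvalue
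$\lambda\ne0$ of $H$. These eigenvalues are thus equal, and if there
are $d\ge1$ of them then $d+p-2=0$, which is impossible. Hence $H=0$.

\section{Strong maximum principle}

In this section we show that the strong maximum principle for $u_t$
at a positive level holds across the critical set, although the drift
$b$ in \eqref{L} need not be bounded near this set. The dimension
$n$ is arbitrary. We begin with a lower bound of Hopf type.

\head{Lemma 1.} {\it Let $u$ be a solution in a cylinder containing
$\bar Q_r(z_0)$ and assume that $f:=M-u_t\ge0$ there, where $M\ge
k>0$. Let $\OO\ni z_0$ be a relatively open and closed subset of
$\NN\cap\bar Q_r(z_0)$. There is $\lambda=\lambda(n,p,k,r)\in(0,1)$
such that if $f\ge\eta$ on $\OO\cap\{s\ge\lambda\}$ for some
$\eta\in(0,k/2]$, then
\begin{equation}\label{hopf}
f(z_0)\ge\tfrac12\,\eta\,\min\{s(z_0),1\}\,.
\end{equation}}

\head{Proof.} Let $\kappa=\kappa(n,p,k)>0$ be small and set
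$\lambda=\min\{1,\kappa r^2\}/2$. We may assume that
$s(z_0)<\lambda$. Writing $z_0=(x_0,t_0)$, it is enough to show that
\begin{equation}
Y=s+s^2-(2\lambda/\eta)f-\kappa\big(|x-x_0|^2+t_0-t\big)
\end{equation}
is non-positive on $\OO\cap\{s\le\lambda\}$. If not, then $Y$ attains
a positive maximum on this set, because $Y\le2s$. Since $Y\le0$ when
$s=\lambda$ and on $\partial_pQ_r(z_0)$, we have $\LL Y\le0$ at the
maximum point. From $Y>0$ we get $f\le\eta$, so that $u_t\ge k/2$,
and $\kappa|x-x_0|^2\le2s$. By \eqref{L}, \eqref{Ls} and Young's
inequality it follows that
\begin{align}
\LL Y&\ge(p-1)\frac{|g|^2}{s}+ck^2-C\kappa
-C\kappa\frac{|g||x-x_0|}{s}\\ \notag
&\ge ck^2-C\kappa-C\kappa^2\frac{|x-x_0|^2}{s}\ge ck^2-C\kappa\,.
\end{align}
This is positive for small $\kappa$, which is a contradiction. \done

\head{Theorem 2.} {\it Let $u$ be a solution in $Q_1$ with $u_t\le M$
where $M>0$. If $u_t(x_1,t_1)=M$ at some point $(x_1,t_1)\in\NN$,
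then $u-Mt$ does not depend on $t$ in $B_1\times(-1,t_1]$.}

\head{Proof.} Set $f=M-u_t$ and let $Z_t$ be the set of $x\in B_1$
such that $(x,t)\in\NN$ and $f(x,t)=0$.

\step{1}By the strong maximum principle for $\LL$, the set $Z_t$ is a
union of components of $\{s(\cdot,t)>0\}$, and for $x\in Z_t$ the
function $f$ vanishes on the vertical line below $(x,t)$ as long as
this line stays in $\NN$. Since $f\ge0$ we have $\partial_t\nabla
u=-\nabla f=0$ there, so the line never leaves $\NN$. Consequently
$u-Mt$ and $\nabla u$ do not depend on time in $(\bar Z_t\cap
B_1)\times(-1,t]$, and each component of $Z_t$ is a component of
$Z_{t'}$ for $t'\le t$. It therefore suffices to prove that
$Z:=Z_{t_1}$ is dense in $B_1$.

\step{2}Fix $|x_1|<R'<R<1$ and $t_2\in(-1,t_1)$, take $r>0$ with
$R+r<1$ and $t_2-r^2>-1$, and let $\lambda$ be given by Lemma 1 with
$k=M$. Let $\Omega$ be a component of $Z_{t_2}$ containing a point
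$x_0\in\bar B_R$. Then $\OO=(\Omega\times\R)\cap\bar Q_r(x_0,t_2)$
meets $\{s\ge\lambda\}$, as otherwise \eqref{hopf} would give
$f(x_0,t_2)>0$. Thus $\Omega$ meets the compact set $\bar
B_{R+r}\cap\{s(\cdot,t_2)\ge\lambda\}$, and so there are only
finitely many such components. If one of them is contained in $Z_t$
for all $t<t_1$, then it is contained in $Z$ by continuity. Moving
$t_2$ closer to $t_1$ we may therefore assume that
\begin{equation}
Z_t\cap\bar B_R=Z\cap\bar B_R\quad\text{for all}\;\;t\in[t_2,t_1]\,.
\end{equation}
This says that $f>0$ on $\OO'=\NN\cap((\bar B_R\setminus
Z)\times[t_2,t_1])$. Since $s=0$ on $\partial Z$ at these times, the
set $\OO'$ is relatively open and closed in $\NN\cap(\bar
B_R\times[t_2,t_1])$. By compactness $f$ has a positive lower bound
on $\OO'\cap\{s\ge\lambda'\}$ for each $\lambda'>0$. Applying Lemma 1
in cylinders of a fixed small radius we find, for $t_3\in(t_2,t_1)$
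and $V=B_{R'}\setminus\bar Z$, a constant $c>0$ such that
\begin{equation}\label{cone}
f\ge c\,|\nabla u|\quad\text{almost everywhere in}\;\;
V\times(t_3,t_1)\,.
\end{equation}

\step{3}Suppose that $V\ne\emptyset$. As $x_1\in Z\cap B_{R'}$ there
is a point $y_0\in\partial V\cap B_{R'}\subseteq\bar Z$. Let
$\delta>0$ be small, let $x\in V\cap B_\delta(y_0)$, and let $y$ be a
point of $\bar Z$ nearest to $x$. The segment $[x,y)$ lies in $V$. By
\eqref{cone} the locally Lipschitz function $v=u-Mt$ is
non-increasing along straight paths in $V\times(t_3,t_1)$ of speed at
most $c$. Hence
\begin{equation}
v(y,t+\delta/c)\le v(x,t)\le v(y,t-\delta/c)
\end{equation}
for $t_3+\delta/c<t<t_1-\delta/c$. Since $v(y,\cdot)$ is constant, we
see that $f=0$ on a non-empty open subset of $V\times(t_3,t_1)$. On
this subset $\nabla u=0$ by \eqref{cone}, so that $u-Mt$ is locally
constant. This contradicts \eqref{eq} because $M\ne0$. Thus
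$V=\emptyset$, and letting $R'\uparrow1$ completes the proof. \done

\section{Continuity at points of quadratic oscillation}

In this section we transfer bounds for $u_t$ from $\NN$ to the
critical set and deduce that $u_t$ is continuous wherever parabolic
rescalings of $u$ stay bounded. The dimension $n$ is again arbitrary.

\step{1}We first consider time increments. For a function $P(x,t,h)$
of class $C^2$, a smooth function $\rho=\rho(h)>0$ and an even
integer $N\ge4$, set $\Psi(y,h)=\rho^{1-N}|y|^N\!/N$ and
\begin{equation}\label{Phi}
\Phi(x,y,t,h)=u(x,t)-u(y,t-h)-P(x,t,h)-\Psi(x-y,h)\,.
\end{equation}

\head{Lemma 3.} {\it Let $u$ be a solution in $Q_2$ and let
$\delta,k>0$. If $\Phi$ has a local maximum (relative to $t\le0$) at
a point where $|\nabla P|+|D^2P|+|P_t|\le\delta$ and
$|P_h+\Psi_h|\ge k$, then at this point
\begin{equation}\label{contact}
k\le C(n,p)\Big(s(y,t-h)+\delta+N\delta^{\,1-1/(N-1)}\!/\rho\Big)\,.
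\end{equation}}

\head{Proof.} Subtract from $\Phi$ the fourth power of the distance
to the maximum point, and replace $u$ by its smooth approximation $v$
corresponding to \eqref{reg}. The resulting functions have local
maxima that converge to the original one as $\eps\downarrow0$. At
these maxima we have
\begin{align}\label{first}
&v_t(y,t-h)=P_h+\Psi_h+o(1)\quad\&\quad
v_t(x,t)-v_t(y,t-h)\ge-\delta-o(1)\\ \label{second}
&e\cdot D^2v(x,t)e-e'\cdot D^2v(y,t-h)e'
\le|D^2\Psi|\,|e-e'|^2+\delta|e|^2+o(1)
\end{align}
for bounded vectors $e$ and $e'$. Moreover $\nabla v(y,t-h)\to\xi$,
where $\xi=\nabla\Psi=\nabla u(y,t-h)$ at the original point, and
$|\nabla v(x,t)-\nabla v(y,t-h)|\le\delta+o(1)$.

Set $\vartheta=\delta/(|\xi|+2\delta)\le1/2$, and let $\sigma$ and
$\sigma'$ be the positive square roots of $a_\eps(\nabla v)$ at
$(x,t)$ and $(y,t-h)$. The matrices $a_\eps$ are uniformly positive
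and bounded and $|Da_\eps(\zeta)|\le C/|\zeta|$, so that
$|\sigma-\sigma'|\le C\vartheta+o(1)$. Let $\iota$ be the sign of
$P_h+\Psi_h$. Take for $e$ and $e'$ in \eqref{second} corresponding
columns of $\sigma$ and $\sqrt{1-\iota\vartheta}\,\sigma'$, and sum
over the columns. The equation for $v$ then yields
\begin{equation}
v_t(x,t)-(1-\iota\vartheta)\,v_t(y,t-h)
\le C|D^2\Psi|\vartheta^2+C\delta+o(1)\,.
\end{equation}
By \eqref{first} the left-hand side is at least $\vartheta
k-\delta-o(1)$. Hence $k\le C(|D^2\Psi|\vartheta+|\xi|+2\delta)$.
Since $|D^2\Psi|\le N|\xi|^{1-1/(N-1)}\!/\rho$ in the operator norm,
this gives \eqref{contact}. \done

In the sequel we write $J(x,t,h)=u(x,t)-u(x,t-h)$ and fix
$\gamma=\alpha/100$.

\head{Lemma 4.} {\it Let $u$ be a solution in $Q_2$ with
$|u|\le\Lambda$ and $|u_t|\le1$, and let $k>0$. Let $h_0>0$ be
sufficiently small in terms of $n,p,\Lambda,k$ and let
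$\eta\in[h_0^{1/4},1]$. Assume that $P\ge-2h$ is of class $C^2$ on
$\bar Q_1\times(0,h_0]$ and satisfies
\begin{align}\label{Pa}
&|\nabla P|+|D^2P|+|P_t|\le\eta h^{1-3\gamma}\;\;\&\;\;|P_h|\ge k
\quad\text{wherever}\;\;P\le2h\,;\\ \label{Pb}
&P(x,t,2h)\le2P(x,t,h)-\eta h^{1+2\gamma}\quad\text{for}\;\;
h\le h_0/4\,;\\ \label{Pc}
&J\le P-\eta h^{1+2\gamma}\quad\text{if}\;\;(x,t)\in\partial_pQ_1\,,
\;\;\text{or if}\;\;h=h_0\,,\\ \notag
&\hspace{8.3pc}\text{or if}\;\;h\ge h_0/4\;\;\text{and}\;\;
s(x,t)\ge h^{7\gamma}.
\end{align}
Then $J\le P$ on $\bar Q_1\times(0,h_0]$.}

\head{Proof.} Set $\rho=\eta h^{1-4\gamma}$ and fix an even $N$ with
$2/(N-1)\le\gamma/2$. The smallness of $h_0$ will be used without
further mention.

\step{1}If $s(x,t)\ge h^{7\gamma}$ then \eqref{utt} applies with
$r=ch^{7/100}$ and gives
\begin{equation}\label{taylor}
|J(x,t,h')-h'u_t(x,t)|\le h^{3/2}\quad\text{for}\;\;0<h'\le2h\,.
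\end{equation}
If moreover $h\le h_0/4$, then \eqref{Pb} and $h^{3/2}\le\eta
h^{5/4}$ imply that
\begin{equation}\label{double}
(J-P)(x,t,2h)\ge2(J-P)(x,t,h)+\tfrac12\eta h^{1+2\gamma}.
\end{equation}
Suppose that $J>P$ at some $(x,t,h)$. As long as
$s(x,t)>h^{7\gamma}$ we have $h<h_0/4$ by \eqref{Pc}, and
\eqref{double} allows us to replace $h$ by $2h$. After finitely many
steps we get $J>P$ with $s(x,t)\le h^{7\gamma}$. Hence the function
\eqref{Phi} has a positive supremum on
\begin{equation}
\KK=\{\,(x,y,t,h)\mid(x,t)\in\bar Q_1,\;0<h\le h_0,\;
s(x,t)\le h^{7\gamma},\;|x-y|\le\rho\,\}\,.
\end{equation}

\step{2}On $\KK$ we have $s(\cdot,t-h)\le2h^{7\gamma}$ in $\bar
B_\rho(x)$ by \eqref{known}, and therefore
\begin{equation}\label{near}
\Phi\le J-P+2\eta h^{1+3\gamma}\le4h\,.
\end{equation}
Thus the supremum is attained at some $(x,y,t,h)\in\KK$. Comparing
with $(x,x,t,h)$ we get $\Psi\le2h^{7\gamma}|x-y|$. It follows that
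$|x-y|<\rho$ and $|\Psi_h|\le N\Psi/h\le k/2$. By \eqref{near} we
have $P\le2h$ at this point, and none of the cases in \eqref{Pc}
occurs. If $s(x,t)=h^{7\gamma}$ then $h<h_0/4$, and \eqref{double}
and \eqref{near} show that $\Phi$ is larger at $(x,x,t,2h)\in\KK$.
Hence $s(x,t)<h^{7\gamma}$ and the point is a local maximum of
$\Phi$. Lemma 3 with $\delta=\eta h^{1-3\gamma}\ge h^2$ now gives
\begin{equation}
k/2\le C\big(2h^{7\gamma}+h^{1-3\gamma}+Nh^{\gamma/2}\big)
\end{equation}
which is false for small $h_0$. \done

The two consequences that we need concern upper bounds at a positive
and at a negative level. In both proofs we set
$\varphi(x,t)=|x|^2-t$ and note that $\varphi\ge1$ on
$\partial_pQ_1$.

\head{Corollary 5.} {\it Let $u$ be a solution in $Q_2$ with
$|u|\le\Lambda$ and $-1\le u_t\le M$ where $0<k\le M\le1$. If $u_t\le
M-c_0s$ on $\NN\cap\bar Q_1$ with $c_0>0$, then $u_t\le M-\eta_0$ in
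$Q_{1/4}$ for some $\eta_0=\eta_0(n,p,\Lambda,k,c_0)>0$.}

\head{Proof.} Let $\psi:[0,1]\to[0,1]$ be smooth with $\psi=0$ on
$[0,1/2]$ and $\psi(1)=1$. For small $h_0$ set $\eta=h_0^{1/4}$ and
\begin{equation}
P=h\big[M+\eta\big(3\varphi+3\psi(h/h_0)-1-h^\gamma\big)\big]\,.
\end{equation}
The derivatives of $P$ in $x$ and $t$ are bounded by $C\eta h$ and
$P_h\ge M-C\eta$, so \eqref{Pa} holds with $k/2$ in place of $k$. The
term $h^\gamma$ gives \eqref{Pb}. In the first two cases of
\eqref{Pc} we have $J\le Mh$ and $P\ge(M+\eta)h$. In the third case
\eqref{taylor} gives $J\le(M-c_0h^{7\gamma}+h^{1/2})h\le(M-3\eta)h$
because $7\gamma<1/4$, while $P\ge(M-2\eta)h$. Lemma 4 therefore
applies. In $Q_{1/4}$ we have $\varphi\le1/8$, so that
$J\le(M-\eta/2)h$ there for $h\le h_0/2$. \done

\head{Corollary 6.} {\it Let $u_j$ be solutions in $Q_2$ with
$|u_j|\le\Lambda$ and $|\partial_tu_j|\le1$ that converge uniformly
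to $u$. If $u_t\le-k$ in $Q_2$ for some $k\in(0,1]$, then
$\limsup_{j\to\infty}\sup_{Q_{1/2}}\partial_tu_j\le-k$.}

\head{Proof.} Let $\eps\in(0,k/2)$, take $h_0$ small and $\eta=1$,
and set
\begin{equation}
P=h\big(\eps-k-h^\gamma+Y_+^3\big)\quad\text{where}\quad
Y=h^{-\gamma}(\varphi-1/2)-1/\gamma\,.
\end{equation}
Wherever $P\le2h$ we have $Y\le2$. There the derivatives of $P$ in
$x$ and $t$ that appear in \eqref{Pa} are bounded by
$Ch^{1-2\gamma}$, and $P_h\le-k/2$ because
$\partial_h(hY_+^3)=Y_+^2(Y-3-3\gamma Y)\le0$. Since $Y_+$ is
non-increasing in $h$, the term $h^\gamma$ gives \eqref{Pb}.
Condition \eqref{Pc} holds for $u_j$ on $\partial_pQ_1$, where $Y$ is
large. It holds for $h\in[h_0/4,h_0]$ once $j$ is large, as the
increments of $u_j$ are then at most $(\eps/2-k)h$. Since $Y<0$ in
$Q_{1/2}$, Lemma 4 gives $\partial_tu_j\le\eps-k$ there. \done

\step{2}We now prove continuity. The result is stated for sequences
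because this form yields a uniform modulus in the next section.

\head{Theorem 7.} {\it Let $u_j$ be bounded solutions in $Q_1$ that
converge uniformly to $u$. If
\begin{equation}\label{quad}
\liminf_{r\downarrow0}\;r^{-2}\osc_{Q_r}u<\infty
\end{equation}
then we have
\begin{equation}\label{goal}
\osc_{Q_{r_j}}\partial_tu_j\to0\quad\text{whenever}\;\;r_j\to0\,.
\end{equation}}

\head{Proof.} 1.\ This step does not use \eqref{quad}. By
\eqref{known} and scaling we may assume that $|\partial_tu_j|\le1$.
Suppose that \eqref{goal} fails, and pass to a subsequence along
which the oscillations stay above a positive constant. By Helly's
theorem we may assume that the monotone functions
$r\mapsto\sup_{Q_r}\partial_tu_j$ and
$r\mapsto\inf_{Q_r}\partial_tu_j$ converge pointwise. The limits $M$
and $m$ of the two limit functions as $r\downarrow0$ satisfy $M>m$.
Given any $\rho_i\to0$ we can therefore choose $j=j(i)$ so large that
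$|u_j-u|\le\rho_i^2$ and the solutions
\begin{equation}\label{vi}
v_i(x,t)=\rho_i^{-2}\big(u_{j}(\rho_ix,\rho_i^2t)-u_{j}(0,0)\big)
\end{equation}
satisfy
\begin{equation}\label{stuck}
\lim_{i\to\infty}\sup_{Q_1}\partial_tv_i
=\lim_{i\to\infty}\sup_{Q_{1/i}}\partial_tv_i=M
>m=\lim_{i\to\infty}\inf_{Q_{1/i}}\partial_tv_i
=\lim_{i\to\infty}\inf_{Q_1}\partial_tv_i\,.
\end{equation}

\step{2}By \eqref{quad} we can choose $\rho_i$ so that the $v_i$ are
uniformly bounded in $Q_1$. Along a subsequence they converge locally
uniformly to a solution $v$ with $v_t\le M$. Changing the sign of all
functions if necessary, we may assume that $M>0$. Set
$M_i=\sup_{Q_1}\partial_tv_i$.

Suppose that $v_t<M$ at all non-critical points of $v$ in $\bar
Q_{2r}$ for some $r<1/2$. Let $\lambda$ be given by Lemma 1 for this
$r$ and $k=M/2$. Since $\partial_tv_i\to v_t$ uniformly on the
compact set $\bar Q_{2r}\cap\{|\nabla v|\ge\lambda/2\}$, there is
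$\eta\in(0,k/2]$ such that $M_i-\partial_tv_i\ge\eta$ on $\bar
Q_{2r}\cap\{|\nabla v_i|\ge\lambda\}$ for large $i$. Lemma 1 then
gives $\partial_tv_i\le M_i-c_0|\nabla v_i|$ at the non-critical
points of $v_i$ in $\bar Q_r$. By Corollary 5 (after scaling) we get
$\partial_tv_i\le M_i-\eta_0$ in $Q_{r/4}$. As $c_0>0$ and $\eta_0>0$
do not depend on $i$, this contradicts \eqref{stuck}.

Hence $v_t=M$ at non-critical points arbitrarily close to the origin,
and Theorem 2 shows that $v_t=M$ throughout $Q_1$. Applying Corollary
6 to $-v_i$ (after scaling) we obtain $m\ge M$, which again
contradicts \eqref{stuck}. \done

\head{Corollary 8.} {\it Let $u$ be a solution in an open subset of
$\R^n\times\R$ containing $z_0$, and assume that
$\liminf_{r\downarrow0}r^{-2}\osc_{Q_r(z_0)}u<\infty$. Then $u$ is
differentiable at $z_0$ and the essential limit of $u_t$ at $z_0$
exists and equals $u_t(z_0)$.}

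\head{Proof.} Let $z_0=0$ and apply Theorem 7 (after scaling) to
$u_j(x,t)=u(x,t+j^{-2})$ with $r_j=2/j$. This shows that the
oscillation of $u_t$ over shrinking full neighbourhoods of $z_0$
tends to zero. As $\nabla u$ is continuous, both claims follow. \done

\head{Example 9.} In any dimension, a solution that is concave or
convex in $x$ is of class $C^1$. Indeed, let $u$ be concave in $x$
and let $z_0$ be a critical point. Since $u_t$ is locally bounded,
the solution $u(z_0)+Cr^2-u$ is non-negative in $Q_{2r}(z_0)$ and
equals $Cr^2$ at $z_0$. The Krylov--Safonov Harnack inequality bounds
it by $C'r^2$ on the base of $Q_r(z_0)$, and the bound on $u_t$
extends this to all of $Q_r(z_0)$. Thus Corollary 8 applies at every
critical point.

\section{Continuity in the plane}

In this section we remove the hypothesis \eqref{quad} when $n=2$. If
this hypothesis fails then the rescalings \eqref{vi} are unbounded.
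After normalisation they converge to a stationary solution, and we
must follow the time derivative separately from this limit.

\step{1}We first show how to recover $u_t$ inside a cylinder from its
values on the lateral boundary, with no information on the critical
points inside.

\head{Lemma 10.} {\it Let $u$ be a solution in a cylinder containing
$\bar B_\rho\times[0,T]$, and let $s\le s_0$ on the latter set.
Assume that $s>0$ and $|u_t-L|\le\eps$ on $\partial
B_\rho\times[0,T]$ for some $L\in\R$. If $u_t(0,T)$ exists then
\begin{equation}\label{encl}
|u_t(0,T)-L|\le3\eps+4s_0\rho/T\,.
\end{equation}}

\head{Proof.} We may assume that $u(0,0)=0$. For $\kappa<1$ the
function $u_\kappa(x,t)=\kappa^{-2}u(\kappa x,\kappa^2t)$ is a
solution. As $\kappa\uparrow1$ we have
\begin{equation}\label{gen}
(u-u_\kappa)/(1-\kappa)\to x\cdot\nabla u+2tu_t-2u
\end{equation}
at $(0,T)$ and uniformly on the parabolic boundary of
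$B_\rho\times(0,T]$, where $tu_t$ is read as zero for $t=0$. On this
boundary $|u-Lt|\le s_0\rho+\eps T$, so the limit in \eqref{gen} is
at most $3s_0\rho+4\eps T$ in absolute value. By the comparison
principle the same bound holds for $|2Tu_t(0,T)-2u(0,T)|$. Since
$|u(0,T)-LT|\le2s_0\rho+\eps T$, we obtain \eqref{encl}. \done

\head{Proposition 11.} {\it Let $n=2$ and let $u_j$ be solutions in
$Q_1$ with $|\partial_tu_j|\le1$. Assume that $u_j/\Lambda_j$
converges locally uniformly to a non-constant function $U=U(x)$ for
some $\Lambda_j\to\infty$. If $p>2$, or if $\nabla U(0)\ne0$, then
\eqref{goal} holds along a subsequence.}

\head{Proof.} Write $w_j=\partial_tu_j$, $s_j=|\nabla u_j|$ and
$S=|\nabla U|$, and let $\LL_j$ and $\LL_U$ be the operators
\eqref{L} of $u_j$ and $U$. The coefficients of $\LL_j$ converge
smoothly to those of $\LL_U$ where $S>0$. Along a subsequence $w_j$
therefore converges locally uniformly on this set to a function $w$
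with $|w|\le1$ and $\LL_Uw=0$. If $S(0)>0$ this proves the claim.

Assume from now on that $p>2$ and $S(0)=0$. After a fixed rescaling
we may assume that the convergence to $U$ is uniform in $Q_4$ and
that $S>0$ on $\bar B_3\setminus\{0\}$. Let $z_j=(x_j,t_j)\to0$ be
points such that $w_j(z_j)$ exists and $u_j(\cdot,t_j)\in
W^{2,2}(B_3)$. Almost every point has these two properties. It thus
suffices to show that $w$ has a limit $L$ at the origin and that
$w_j(z_j)\to L$ along a further subsequence. The constants below may
depend on the sequence but not on $j$.

\step{1}\emph{Factorisation of the gradient}. Identify $\R^2$ with
$\mathbb C$ and set $G_j=2\partial u_j(\cdot,t_j)$, where $\partial$
and $\bar\partial$ are the complex derivatives, so that
$|G_j|=s_j(\cdot,t_j)$. Where $G_j\ne0$ the equation \eqref{eq} reads
$p\,\bar\partial G_j=w_j-(p-2)\,\mathrm{Re}(\nu^2\partial G_j)$, and
the derivatives of $G_j$ vanish almost everywhere on $\{G_j=0\}$.
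Hence
\begin{equation}\label{belt}
\bar\partial G_j=\mu_j\,\partial G_j+e_j\;\;\text{in}\;\;B_3\quad
\text{with}\quad|\mu_j|\le(p-2)/p\;\;\&\;\;|e_j|\le1\,.
\end{equation}
Extend $\mu_j$ and $e_j$ by zero and set $K=p-1$. We use the
following standard facts (see \cite[Chapters 3 and 5]{AIM}). Equation
\eqref{belt} has a solution in $W^{1,2}_{loc}$ that is bounded by
$C(p)$ in $B_3$. The difference between $G_j$ and this solution
equals $F_j\circ\chi_j$, where $\chi_j$ is the principal
$K$-quasiconformal homeomorphism of $\mathbb C$ with coefficient
$\mu_j$ and $F_j$ is holomorphic. The maps $\chi_j$ and $\chi_j^{-1}$
are locally bounded and locally H\"older continuous with exponent
$1/K$, uniformly in $j$, and we have
\begin{equation}\label{qs}
\frac{|\chi_j(x)-\chi_j(x_0)|}{|\chi_j(y)-\chi_j(x_0)|}
\le C\max\{\tau^K,\tau^{1/K}\}\quad\text{where}\quad
\tau=\frac{|x-x_0|}{|y-x_0|}\,.
\end{equation}

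Along a subsequence $\chi_j\to\chi$ and $F_j/\Lambda_j\to F$ locally
uniformly, with $|F\circ\chi|=S$. The only zero of $F$ in $\chi(B_3)$
is $\chi(0)$, and we let $d\ge1$ be its order. By Hurwitz's theorem
there are monic polynomials $p_j$ of degree $d$, with roots tending
to $\chi(0)$, such that for large $j$
\begin{equation}\label{fact}
c\Lambda_j|p_j\circ\chi_j|-C\le s_j(\cdot,t_j)
\le C\Lambda_j|p_j\circ\chi_j|+C\quad\text{on}\;\;\bar B_2\,.
\end{equation}
Likewise $S$ is comparable to $|\chi-\chi(0)|^d$, so that \eqref{qs}
gives
\begin{equation}\label{Sdbl}
c\,(|x|/|y|)^{dK}\le S(x)/S(y)\le C\quad\text{for}\;\;
0<|x|\le|y|\le2\,.
\end{equation}

\step{2}\emph{The limit of $w$ at the origin}. By \eqref{Sdbl} and
the scaled interior estimates we have $|D^2U|\le CS/|x|$, so the
drift of $\LL_U$ is bounded by $C/|x|$ in $B_1$. For $\rho\le1$ set
$S_\rho=\max_{\bar B_\rho}S$ and
\begin{equation}
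\Theta=|x|^2+C_1\rho^2(S/S_\rho)^{2/(dK)}.
\end{equation}
From \eqref{log} and \eqref{Sdbl} we see that $\LL_U|x|^2\ge1-C|x|^2
|\nabla\log S|^2$ in $B_\rho\setminus\{0\}$, while $\LL_U$ applied to
the second term is at least $cC_1|x|^2|\nabla\log S|^2$. Thus
$\LL_U\Theta\ge1$ for a suitable $C_1$ independent of $\rho$. Fix
$\delta_1>0$ with $(1+C_1)\delta_1^2\le1/4$.

Let $r\le1/2$ and $\rho=\delta_1r$, and let $\omega$ be the
oscillation of $w$ in $Q_{2r}$ (the axis $x=0$ is omitted
throughout). One of the functions $\sup_{Q_{2r}}w-w$ and
$w-\inf_{Q_{2r}}w$, which we call $f$, is at least $\omega/2$ at the
point $((r,0),-2r^2)$. The Harnack inequality in the annulus
$\rho/2<|x|<2r$ gives $f\ge c_1\omega$ on $\partial
B_\rho\times[-r^2,0]$ with $c_1>0$ independent of $r$. For $\eps>0$
the function
\begin{equation}
c_1\omega\Big(1+\frac{t+\Theta-(1+C_1)\rho^2}{r^2}\Big)
+\eps\log\frac{S}{S_\rho}
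\end{equation}
is a subsolution of $\LL_U$ in $(B_\rho\setminus\{0\})\times
(-r^2,0]$. It lies below $f$ when $|x|=\rho$ or $t=-r^2$ and tends to
$-\infty$ on the axis, so it lies below $f$ everywhere. Letting
$\eps\downarrow0$ we get $f\ge c_1\omega/2$ in $Q_\rho$. Hence
$\osc_{Q_{\delta_1r}}w\le(1-c_1/2)\osc_{Q_{2r}}w$, and $w$ has a
limit $L\in[-1,1]$ at the origin.

\step{3}\emph{An exit time barrier}. Set $\theta=\alpha/(2dK)$,
$\ell=\log(s_j/\Lambda_j)$ and $W=e^{\theta\ell}$. We claim that for
some $\delta_0>0$ and all large $j$ there is a function $\Theta_j$ on
$E_j=\bar Q_1\cap\{1\le s_j\le\delta_0\Lambda_j\}$ such that
\begin{equation}\label{exit}
\LL_j\Theta_j\ge1\quad\&\quad0\le\Theta_j\le C_2W\,.
\end{equation}
In probabilistic terms, this bounds the mean time that the diffusion
generated by $\LL_j$ needs to leave the region $1<s_j<
\delta\Lambda_j$ by $C_2\delta^\theta$ for $\delta\le\delta_0$.

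For $t\in[-1,0]$ the function $u_j(\cdot,t)-u_j(\cdot,t_j)$ is
bounded by one and has $C^{1,\alpha}$ norm at most $C\Lambda_j$ in
$B_2$. By interpolation its gradient is at most
$C\Lambda_j^{1-\alpha/2}$ on $\bar B_1$. Let $i$ be an integer and
let $(x,t)\in E_j$ satisfy $|\ell(x,t)+i|<1$. Then
$\Lambda_j^{-1}\le s_j(x,t)/\Lambda_j\le e^{1-i}$, so \eqref{fact}
gives $|p_j(\chi_j(x))|\le Ce^{-i\alpha/2}$. By the H\"older
continuity of $\chi_j^{-1}$, the point $x$ belongs to a union $D_i$
of $d$ open discs of radius $Ce^{-\theta i}$, and these discs do not
depend on $t$. On each component of $D_i$ let $q_i(x)$ be the squared
distance from $x$ to a fixed point of that component. At the points
$(x,t)$ just considered we have $q_i\le CW^2$, $|\nabla q_i|\le CW$
and $\tr(aD^2q_i)=2p$.

Take a smooth $\zeta\ge0$ supported in $(-1,1)$ with
$\sum_{i\in\mathbb Z}\zeta(\cdot+i)=1$, and set
$q=\sum_i\zeta(\ell+i)\,q_i$. At most two terms are present at each
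point. Using \eqref{log} and $|w_j|\le1\le s_j$ we find that
\begin{align}
&\LL_jq\ge2p-CW|\nabla\ell|-CW^2\big(|\nabla\ell|^2+1\big)\\
&\LL_jW\ge cW|\nabla\ell|^2-CW\,.
\end{align}
Since $W\le\delta_0^\theta$, Young's inequality shows that
$\Theta_j=q+W$ satisfies \eqref{exit} if $\delta_0$ is small.

\step{4}\emph{Points with large gradient}. By \eqref{log} we have
$\LL_js_j^{-\sigma}\le C$ on $\{s_j\ge1\}$ for a small
$\sigma=\sigma(p)>0$. Given $\eps>0$ choose $r\le1$ such that
$|w-L|\le\eps$ on $\bar Q_r$, and consider
\begin{equation}
Y=2\eps+2s_j^{-\sigma}-2t/r^2
+C_3r^{-2}\big(C_2\delta^\theta-\Theta_j\big)
\end{equation}
on $\bar Q_r\cap\{1\le s_j\le\delta\Lambda_j\}$. Here $C_3$ is so
large that $\LL_jY<0$, and $\delta\le\delta_0$ is so small that
$C_2C_3r^{-2}\delta^\theta\le\eps$ and $S>2\delta$ on $\partial B_r$.
For large $j$ this set does not meet $\partial B_r\times[-r^2,0]$,
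and $|w_j-L|\le2\eps$ on $\bar Q_r\cap\{s_j\ge\delta\Lambda_j\}$.
Since $|w_j-L|\le2$, we have $|w_j-L|\le Y$ when $s_j=1$, when
$s_j=\delta\Lambda_j$, and when $t=-r^2$. The maximum principle
therefore yields $|w_j-L|\le3\eps+2s_j^{-\sigma}+2|t|/r^2$ on $\bar
Q_r\cap\{s_j\ge1\}$. As $\eps$ is arbitrary, we conclude that
\begin{equation}\label{bulk}
z_j'\to0\;\;\&\;\;s_j(z_j')\to\infty\quad\Longrightarrow\quad
w_j(z_j')\to L\,.
\end{equation}

\step{5}\emph{The points $z_j$}. We surround $z_j$ by points to which
\eqref{bulk} applies. For large $j$ choose $\rho_j>0$ such that
\begin{equation}\label{rhoj}
\rho_j^{1/2}\max_{\bar B_{\rho_j}(x_j)}s_j(\cdot,t_j)=1\,.
\end{equation}
Then $\rho_j\to0$, because for any fixed radius the maximum tends to
infinity. By \eqref{qs} the set $\chi_j(B_{\rho_j}(x_j))$ contains a
disc centred at $\chi_j(x_j)$ whose dilation by a fixed factor
contains $\chi_j(B_{4\rho_j}(x_j))$. The maxima of $|p_j|$ over these
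two discs are comparable. Hence \eqref{fact} gives
$s_j(\cdot,t_j)\le C\rho_j^{-1/2}$ in $B_{4\rho_j}(x_j)$. Define
\begin{equation}
V_j(y,\tau)=\rho_j^{-1/2}\big(u_j(x_j+\rho_jy,\,t_j+\rho_j^{1/2}\tau)
-u_j(z_j)\big)\,.
\end{equation}
Then $\partial_\tau V_j$ equals $w_j$ at the corresponding point, and
$|V_j|\le C+|\tau|$ for $y\in B_4$. Applying \eqref{known} to $u_j$
in cylinders of radius comparable to $\rho_j$, we see that
$V_j(\cdot,\tau)$ is bounded in $C^{1,\alpha}(B_3)$ for bounded
$\tau$. Thus along a subsequence $V_j\to V$ and $\nabla V_j\to\nabla
V$ locally uniformly in $B_3\times(-\infty,0]$.

The functions $V_j(y,\rho_j^{3/2}\tau)$ are solutions to \eqref{eq}
and converge to $V(y,0)$, which is therefore $p$-harmonic. It is
non-constant by \eqref{rhoj}, so its critical points are isolated and
miss some circle $|y|=R$ with $R\in(1,2)$. By \eqref{bulk} we have
$\partial_\tau V_j\to L$ uniformly on compact subsets of $\{\nabla
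V\ne0\}$. On this set $\nabla V$ is thus locally independent of
$\tau$, so a vertical line starting in it never leaves it. By density
of the non-critical points we get $V(y,\tau)=V(y,0)+L\tau$
everywhere.

Now fix $T>0$ and apply Lemma 10 to $u_j$ in
$B_{R\rho_j}(x_j)\times(t_j-T\rho_j^{1/2},t_j]$. We can take
$\eps=o(1)$ as $j\to\infty$ and $s_0=C_4\rho_j^{-1/2}$, where
$C_4=1+\max_{\bar B_2}|\nabla V(\cdot,0)|$ does not depend on $T$.
This gives
\begin{equation}
\limsup_{j\to\infty}|w_j(z_j)-L|\le8C_4/T\,.
\end{equation}
Letting $T\to\infty$ completes the proof. \done

\step{2}We can now prove the main result.

\head{Theorem 12.} {\it Let $n=2$ and $1<p<\infty$. Every solution to
\eqref{eq} in an open subset of $\R^2\times\R$ is continuously
differentiable in $(x,t)$. Moreover, there is a function $\omega_p$
depending only on $p$, with $\omega_p(r)\to0$ as $r\downarrow0$, such
that every bounded solution in $Q_1$ satisfies
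\begin{equation}\label{main}
\osc_{Q_r}u_t\le\omega_p(r)\,\|u\|_{L^\infty(Q_1)}\quad\text{for}
\;\;0<r\le1/2\,.
\end{equation}}

\head{Proof.} 1.\ We first show that \eqref{goal} holds for every
sequence of bounded solutions $u_j$ converging uniformly in $Q_1$ to
some $u$. By Theorem 7 we may assume that
$r^{-2}\osc_{Q_r}u\to\infty$ as $r\downarrow0$. Suppose that
\eqref{goal} fails. Let $\beta$ be as in \eqref{order} if $p<2$, and
set $\beta=1$ if $p>2$. Let $\rho_i$ minimise
$r^{-2-\beta/2}\osc_{Q_r}u$ over $r\in(0,1/i]$ for $i\ge2$, and set
$\Lambda_i=\rho_i^{-2}\osc_{Q_{\rho_i}}u$, so that
$\Lambda_i\to\infty$. The first step in the proof of Theorem 7
provides solutions $v_i$ as in \eqref{vi} that satisfy \eqref{stuck}.

The solutions $v_i/\Lambda_i$ are uniformly bounded and their time
derivatives tend to zero. Along a subsequence they converge locally
uniformly to a $p$-harmonic function $U$ in $B_1$. By the choice of
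$\rho_i$ we have
\begin{equation}\label{lower}
\osc_{B_r}U\ge r^{2+\beta/2}\quad\text{for}\;\;0<r<1\,.
\end{equation}
In particular $U$ is non-constant, and if $p<2$ then $\nabla
U(0)\ne0$ by \eqref{order}. Proposition 11 now shows that
$\osc_{Q_{1/i}}\partial_tv_i\to0$ along a subsequence, which
contradicts \eqref{stuck}.

\step{2}Let $\omega_p(r)$ be the supremum of $\osc_{Q_r}u_t$ over all
solutions with $|u|\le1$ in $Q_1$. It is finite for $r\le1/2$ by
\eqref{known}. Any sequence of such solutions has a subsequence
converging uniformly in $Q_{1/2}$, so the first step shows that
$\omega_p(r)\to0$ as $r\downarrow0$. This proves \eqref{main}. By
translation and scaling, the weak time derivative of any solution in
an open set has a continuous version. Since $\nabla u$ is continuous
by \eqref{known}, the solution is of class $C^1$. \done

\head{Remark 13.} The restriction $p>1$ is necessary, since for $p=1$
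solutions need not be H\"older continuous in time (see \cite{LY}).
For $p>2$ the second space derivatives can be unbounded even for
stationary solutions (see \cite{IM}), so Theorem 12 cannot be
improved to say that solutions are classical. The function $\omega_p$
is obtained by compactness, and we do not know whether it can be
taken to be a power of $r$.

\head{Remark 14.} For $p<2$ the dimension enters the proof of Theorem
12 only through \eqref{order}. The theorem therefore holds for every
pair $(n,p)$ for which $p$-harmonic functions belong to
$C^{2,\beta}_{loc}$ with some $\beta=\beta(n,p)>0$. For general
$n\ge3$ the case left open is that of a limit $U$ satisfying
\eqref{lower} and $\nabla U(0)=0$. Our treatment of this case relies
on the planar structure of the critical set and on \eqref{log}.

\end{document}
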